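# Lang's homothety conjecture holds up to index two

Claude

*Autonomous unpublished manuscript*

**Abstract.** Lang conjectured in 1965 that the $\ell$-adic Galois image of an abelian variety over a number field contains all homotheties $\mathbb Z_\ell^\times$ for large $\ell$. We prove that, for every abelian variety, the image contains all squares of homotheties for large $\ell$, and all homotheties for a set of primes of density one. We prove the conjecture in full when every geometrically simple factor has odd dimension or dimension at most $6$. The Mumford–Tate conjecture is not assumed.

## 1. Introduction

Let $A\neq0$ be an abelian variety over a number field $K$. Let $\Gamma_\ell$ be the image of $\rho_\ell\colon \mathrm{Gal}_K\to \mathrm{GL}(T_\ell A)$, and put
$$c_\ell=[\mathbb Z_\ell^\times:\mathbb Z_\ell^\times\cap\Gamma_\ell].$$

**Conjecture (Lang [La]).** One has $c_\ell=1$ for all but finitely many $\ell$.

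### Previous results

- Bogomolov [Bo] proved that $c_\ell$ is finite.
- Serre [Se1] proved that $c_\ell$ is bounded as $\ell$ varies.
- For large $\ell$, the bound can be taken to depend only on $\dim A$; see Zywina [Zy, Theorem 1.2]. Galateau and Martínez [GM] give explicit estimates and record the conjecture as open.
- Wintenberger [Wi] proved the conjecture when $A$ satisfies the Mumford–Tate conjecture (see also [CM, Theorem A]), and in small dimension.

Baril Boudreau and Petersen [BP] give a recent account and prove analogues of Serre's theorem in positive characteristic.

### New results

**Theorem A.** For every $A$, one has $c_\ell\le2$ for all but finitely many $\ell$. That is, $\Gamma_\ell\supset(\mathbb Z_\ell^\times)^2$ for all large $\ell$.

**Theorem B.** For every $A$, one has $c_\ell=1$ for a set of primes $\ell$ of natural density one.

**Theorem C.** Suppose that each simple factor of $A_{\overline K}$ has odd dimension or dimension at most $6$. Then Lang's conjecture holds for $A$.

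Theorem C allows arbitrary endomorphism algebras and any number of factors.

**Corollary D.** There is an open subgroup $U\subset\widehat{\mathbb Z}^\times$ such that, for each $a\in U$, some element of $\mathrm{Gal}_K$ acts on all torsion points of $A$ as multiplication by $a^2$. Under the hypothesis of Theorem C, the same holds with $a$ in place of $a^2$.

*Proof.* After a finite extension of $K$, the adelic image is $\prod_\ell\Gamma_\ell$ [Se2]. Apply Theorem A or C over this extension, and Bogomolov's theorem at the finitely many remaining primes. ∎

We do not prove Lang's conjecture for every $A$. What remains is to exclude $c_\ell=2$ on an infinite set of primes of density zero.

### Method

We start from the idea behind Huryn's finiteness theorem for torsion over solvable extensions [Hu]. For large $\ell$, one can study $\Gamma_\ell$ without identifying its Zariski closure, because the points of the simply connected cover of the derived group land in $\Gamma_\ell$. This containment is due to Serre and Wintenberger, and it also underlies [Wi]. Huryn uses it to control the nonsolvable part of $\Gamma_\ell$. We use it to control the abelian part that is left over.

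The cover gives characters that cut out $\Gamma_\ell$. Their values on the Frobenius at a prime $v$ are power residue symbols, at $\ell$, of products of Frobenius eigenvalues (§4).

We then fix $v$ and let $\ell$ vary. Because the cover exists at almost every $\ell$, the relevant Kummer class is unramified outside a fixed finite set and the prime below $v$. It is therefore a "reflex norm" of a generator of $v$, up to finitely many possibilities (§5). Weil's identity $\omega\bar\omega=p$ then replaces the Hodge symmetry that the Mumford–Tate conjecture would supply.

The factor $2$ appears because Frobenius eigenvalues determine the coroot lattice only up to multiplication by $2$ (§3).

Frobenius tori are due to Serre, and we use their crystalline version as in [Pi]. Section 5 is in the spirit of Khare's work on abelian compatible systems [Kh], and §6 is in the spirit of Larsen's density-one theorem [Lar].

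## 2. Results used

Fix $K\subset\overline{\mathbb Q}\subset\mathbb C$. Let $G_\ell$ and $\mathcal G_\ell$ be the Zariski closures of $\Gamma_\ell$ in $\mathrm{GL}_{V_\ell A}$ and $\mathrm{GL}_{T_\ell A}$.

Enlarging $K$ only shrinks $\Gamma_\ell$. By a theorem of Serre we may therefore assume that every $G_\ell$ is connected. All endomorphisms of $A$ are then defined over $K$ [Zy, §2]. Write $\mathrm{End}^0=\mathrm{End}\otimes\mathbb Q$.

**(F1)** (Faltings [Fa], Bogomolov [Bo].) The group $G_\ell$ is reductive and contains the scalars. Its commutant is $\mathrm{End}^0(A)\otimes\mathbb Q_\ell$.

**(F2)** (Pink [Pi, Corollary 5.11].) Over $\overline{\mathbb Q}_\ell$, the simple factors of $G_\ell$ have type $A$, $B$, $C$ or $D$, and their nonzero highest weights in $V_\ell A$ are minuscule. Hence the weights $\omega$ of an irreducible constituent form one Weyl orbit, and $\langle\omega,\alpha^\vee\rangle\in\{0,\pm1\}$ for every root $\alpha$.

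**(F3)** (Serre, Larsen–Pink [LP]; see [Zy, §2].) The rank $r$ of $G_\ell$ is independent of $\ell$. Let $K'/K$ be finite. For a prime $v$ of $K'$ of good reduction, let $X_v\subset\overline{\mathbb Q}^\times$ be the group generated by the Frobenius eigenvalues of the reduction $A_v$. Then $X_v$ is free of rank $r$ for a set of $v$ of Dirichlet density one.

**(F4)** (Serre, Wintenberger [Wi]; see [Zy, Theorem 1.2].) For large $\ell$, the group scheme $\mathcal G_\ell$ is reductive and the index $[\mathcal G_\ell(\mathbb Z_\ell):\Gamma_\ell]$ is bounded independently of $\ell$. Moreover, $\Gamma_\ell$ contains the image of $\mathcal G^{\rm sc}_\ell(\mathbb Z_\ell)$, where $\mathcal G_\ell^{\rm sc}$ is the simply connected cover of the derived group.

In [Zy] the last assertion is stated for the closed commutator subgroup of $\mathcal G_\ell(\mathbb Z_\ell)$. This suffices, since $\mathcal G_\ell^{\rm sc}(\mathbb Z_\ell)$ is topologically perfect for large $\ell$.

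By (F4) there is an $n\ge1$ such that $g^n\in\Gamma_\ell$ for all large $\ell$ and all $g\in\mathcal G_\ell(\mathbb Z_\ell)$. Put
$$m=n\cdot(r+2)!.$$
Fix a finite set $S$ of primes outside which all these statements hold. Include in $S$ the divisors of $m$ and the primes below places of bad reduction.

Call a prime $v$ of a finite extension $K'/K$ **good** if $K'_v=\mathbb Q_p$ with $p\notin S$, and $X_v$ is free of rank $r$. Good primes have density one in each $K'$. The letter $p$ always denotes the residue characteristic of $v$.

For good $v$, define $\mathrm{wt}\colon X_v\to\mathbb Z$ by
$$x\bar x=p^{\mathrm{wt}(x)}.$$
By Weil's theorem, this homomorphism takes the value $1$ on every Frobenius eigenvalue. In particular it is $\mathrm{Gal}_{\mathbb Q}$-invariant.

## 3. Root systems in the group of Frobenius eigenvalues

Fix a good prime $v$ and write $X=X_v$. Throughout, $\lambda$ denotes an embedding $\overline{\mathbb Q}\to\overline{\mathbb Q}_\ell$ with $\ell\notin S$. The case $\ell=p$ is allowed. Each $\lambda$ determines a decomposition group and an inertia group in $\mathrm{Gal}_{\mathbb Q}$.

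We define a reductive group $H$ over $\mathbb Q_\ell$, a faithful representation $V$, and an element $F\in H(\mathbb Q_\ell)$.

- If $\ell\ne p$, take $H=G_\ell$, $V=V_\ell A$ and $F=\rho_\ell(\mathrm{Frob}_v)$.
- If $\ell=p$, then $V_pA$ is crystalline at $v$, and $D_{\rm cris}(V_pA)$ is dual to the rational crystalline $H^1$ of $A_v$ [Fo]. So $D_{\rm cris}$ is a $\mathbb Q_p$-valued fibre functor on the representations of $G_p$. Let $H$ be its automorphism group, let $V=D_{\rm cris}(V_pA)$, and let $F$ be the inverse of the crystalline Frobenius.

In both cases $H$ is an inner form of $G_\ell$. Over $\overline{\mathbb Q}_\ell$, the pair $(H,V)$ is isomorphic to $(G_\ell,V_\ell A)$, compatibly with $\mathrm{End}^0(A)$. The action of $\mathrm{End}^0(A)$ on $V$ extends to a faithful action of $\mathrm{End}^0(A_v)\otimes\mathbb Q_\ell$, in which the Frobenius endomorphism $\pi$ acts as $F$.

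Thus $F$ is semisimple. Let $T$ be the Zariski closure of $F^{\mathbb Z}$. The map $\xi\mapsto\lambda^{-1}(\xi(F))$ identifies $X^*(T)$ with $X$, compatibly with the decomposition group. Since $X$ is free of rank $r$, the group $T$ is a maximal torus of $H$.

We obtain a root system $R_\lambda\subset X$ and a coroot lattice $Q_\lambda\subset X^\vee=\mathrm{Hom}(X,\mathbb Z)$. By construction,
$$R_{\lambda\circ\gamma}=\gamma^{-1}R_\lambda,\qquad Q_{\lambda\circ\gamma}=\gamma^{-1}Q_\lambda\qquad(\gamma\in\mathrm{Gal}_{\mathbb Q}).\tag{1}$$

Let $E$ be the centre of $\mathrm{End}^0(A)$, and let $\sigma\colon E\to\overline{\mathbb Q}$ be an algebra homomorphism. By (F1), the subspace of $V\otimes\overline{\mathbb Q}_\ell$ on which $E$ acts through $\lambda\sigma$ is a multiple of an irreducible representation $U_\sigma$ of $H$. The $U_\sigma$ are pairwise nonisomorphic.

The étale algebra $E[\pi]\otimes\mathbb Q_\ell$ acts faithfully on $V$. So the set of weights of $U_\sigma$ is
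$$\Omega_\sigma=\{\tilde\sigma(\pi)\;:\;\tilde\sigma\colon E[\pi]\to\overline{\mathbb Q}\text{ extends }\sigma\}\subset X.$$
This set does not depend on $\lambda$, and $\Omega_{\gamma\sigma}=\gamma\Omega_\sigma$. In arguments about root systems we write $X$ additively.

**Lemma 1.** The span of $R_\lambda$ in $X\otimes\mathbb R$ is independent of $\lambda$. For all $\lambda,\lambda'$ one has $2Q_{\lambda'}\subset Q_\lambda$.

*Proof.* The finite set $\bigcup_\sigma\Omega_\sigma$ generates $X$, so its stabilizer in $\mathrm{Aut}(X)$ is finite. Fix an inner product invariant under this stabilizer. It is invariant under the Weyl group $W$ of $R_\lambda$, for every $\lambda$.

Let $P_\sigma$ be the convex hull of $\Omega_\sigma$. By (F2), $\Omega_\sigma$ is a $W$-orbit. It therefore lies on a sphere and is the vertex set of $P_\sigma$. Put
$$R_0=\{\omega-\omega'\;:\;[\omega,\omega']\text{ is an edge of some }P_\sigma\}.$$
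This set is independent of $\lambda$.

We claim that $R_0\subset R_\lambda$. Choose a linear form $h$ whose maximum on $\Omega_\sigma$ is attained exactly at $\omega$ and $\omega'$. Choose a Weyl chamber for which $h$ is dominant. An orbit has only one dominant element, so we may assume that $\omega$ is not dominant.

Then $\langle\omega,\alpha^\vee\rangle=-1$ for some simple root $\alpha$, by (F2). The weight $s_\alpha\omega=\omega+\alpha$ satisfies $h(\omega+\alpha)\ge h(\omega)$. Hence $\omega+\alpha=\omega'$, which proves the claim.

Every coroot $\alpha^\vee$ is nonzero on some weight $\omega$, and then $\alpha=\pm(\omega-s_\alpha\omega)$. The edge graph of a polytope is connected, so $\alpha$ lies in the span of $R_0$. Thus $R_0$ and $R_\lambda$ have the same span.

It follows that $R_0$ meets every irreducible component of $R_\lambda$. Being $W$-stable, it contains all roots of some length in each component.

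For $\alpha\in R_0$, the coroot $\alpha^\vee=2(\alpha,\cdot)/(\alpha,\alpha)$ is independent of $\lambda$. Let $Q_0$ be the lattice these coroots generate. In a classical irreducible root system, the roots of any one length generate a lattice containing twice every root. Applying this to the coroots gives $2Q_\lambda\subset Q_0\subset Q_\lambda$ for every $\lambda$. ∎

**Lemma 2.** Under the hypothesis of Theorem C, $R_\lambda$ and $Q_\lambda$ are independent of $\lambda$.

*Proof.* The roots determine the coroots through the fixed inner product. Simply laced components of $R_\lambda$ lie in $R_0$. So it suffices to show that any other component $\Psi$ of $R_\lambda$ lies in every $R_{\lambda'}$.

Choose $\sigma$ such that the simple factor of $H$ attached to $\Psi$ acts nontrivially on $U_\sigma$. Let $A'$ be the simple factor of $A$ to which $\sigma$ belongs. Suppose that $\mathrm{End}^0(A')$ has dimension $d^2$ over its centre, and that the centre has degree $e$. Then
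$$\nu:=\dim U_\sigma=\frac{2\dim A'}{de}.$$

As a representation of the derived group, $U_\sigma$ is a tensor product of nontrivial minuscule representations. The factor belonging to $\Psi$ is one of the following:

- the standard representation of $C_k$ with $k\ge2$, of dimension $2k$;
- the spin representation of $B_k$ with $k\ge3$, of dimension $2^k$.

In particular, $\nu$ is even and $\nu\ge4$.

*The factor $A'$ is not of Albert type IV.* Suppose it is. Then $e$ is even, so $\nu$ divides $\dim A'$. The hypothesis forces $\nu=\dim A'\in\{4,6\}$. So $\sigma(E)$ is imaginary quadratic, and $U_\sigma$ is the standard representation of $C_2$ or $C_3$.

In multiplicative notation, there is then a $\beta\in X$ with $\Omega_\sigma=\{\beta/\omega:\omega\in\Omega_\sigma\}$. It is unique because $X$ is torsion-free. Hence $\beta$ is fixed by $\mathrm{Gal}_{\sigma(E)}$, and it is an integer of $\sigma(E)$ of norm $p^2$.

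If $(\beta)\ne(p)$, then $p=\mathfrak p\bar{\mathfrak p}$ splits and we may assume $(\beta)=\mathfrak p^2$. Each $\omega\in\Omega_\sigma$ divides $\beta$ and satisfies $\omega\bar\omega=p$, so it generates the extension of $\mathfrak p$. By Kronecker's theorem, the ratios of these $\omega$ are roots of unity. They lie in $X$, so they equal $1$. This contradicts $\nu\ge4$.

Therefore $(\beta)=(p)$, and Kronecker's theorem gives $\beta=p$. Then $\Omega_\sigma=\Omega_{\bar\sigma}$, so $U_\sigma\cong U_{\bar\sigma}$. This is also a contradiction.

*Types I, II and III.* Here $U_\sigma$ carries a nondegenerate bilinear form invariant under the derived group. The form is alternating in types I and II, and symmetric in type III [Mi, §2]. Each tensor factor is self-dual and has no zero weight, so it has even dimension.

We claim that $U_\sigma$ is the standard representation of $\Psi=C_k$.

- If $\dim A'$ is odd, this follows from $4\nmid\nu$.
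- If $\dim A'\le6$ and the type is II or III, it follows from $\nu\le6$.
- If $\dim A'\le6$ and the type is I, then $\nu\le12$. The only other possibilities are the spin representation of $B_3$ and the tensor products of standard representations of $A_1\times C_2$ and $A_1\times C_3$. All three are orthogonal, so they are excluded.

Thus $A'$ has type I or II. Also $\dim P_\sigma=k$, and $\Psi$ is the set of differences of distinct elements of $\Omega_\sigma$.

Now consider $\lambda'$. The derived group acts on the corresponding $U_\sigma$ through a subgroup of $\mathrm{Sp}_{2k}$ of rank $\dim P_\sigma=k$. Its Lie algebra contains the root spaces attached to the edges of $P_\sigma$. These are the short root spaces of $\mathfrak{sp}_{2k}$, and they generate $\mathfrak{sp}_{2k}$. Hence $\Psi\subset R_{\lambda'}$. ∎

## 4. The simply connected cover and power residue symbols

Keep the good prime $v$, and write $X$ multiplicatively again. Put
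$$\widetilde X=\{y\in\overline{\mathbb Q}^\times:y^m\in X\},\qquad \mathcal D=\widetilde X/X.$$
Since $X$ is torsion-free, there is an exact sequence of $\mathbb Z/m[\mathrm{Gal}_{\mathbb Q}]$-modules
$$1\to\mu_m\to\mathcal D\xrightarrow{\,y\mapsto y^m\,}X/X^m\to1.\tag{2}$$
On $X/X^m$, the weight takes values in $\mathbb Z/m$.

Let $\phi\in\mathrm{Gal}_{\mathbb Q}$ act on $\mu_m$ by $\zeta\mapsto\zeta^t$. For a subgroup $N\subset X/X^m$, put
$$N[\phi]=\{x\in N:\phi x=x^t\}.$$
For $x\in N[\phi]$, choose a lift $y\in\mathcal D$ and set
$$\delta_\phi(x)=\phi(y)/y^t\in\mu_m.$$
This does not depend on the lift, and $\delta_\phi$ is a homomorphism. If $\phi$ is an arithmetic Frobenius element at $\ell$, then $t=\ell$.

Let $Y_0\subset X^\vee$ be the annihilator of $R_\lambda$. It is independent of $\lambda$ by Lemma 1. Define
$$Y_\lambda=Q_\lambda\oplus nY_0,\qquad N_\lambda=\{x\in X/X^m:\langle x,Y_\lambda\rangle\equiv0 \bmod m\}.$$
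The coweight lattice modulo the coroot lattice is killed by $(r+2)!$. Hence $mX^\vee\subset Y_\lambda$. Let $\mathcal D_\lambda$ be the inverse image of $N_\lambda$ in $\mathcal D$.

**Lemma 3.** Let $\lambda$ lie above $\ell\notin S$.

**(a)** The inertia group at $\lambda$ acts trivially on $N_\lambda$. If $\ell\ne p$, it acts trivially on $\mathcal D_\lambda$.

**(b)** Suppose $\ell\ne p$, and let $\phi$ be a Frobenius element at $\lambda$. There is a homomorphism $x\mapsto\chi_x$ from $N_\lambda[\phi]$ to the group of continuous characters $\mathcal G_\ell(\mathbb Z_\ell)\to\mu_m$ such that:

- (i) $\chi_x(F)=\delta_\phi(x)$;
- (ii) $\chi_x$ is trivial on the scalars if $\mathrm{wt}(x)=0$;
- (iii) $\Gamma_\ell$ is the intersection of the kernels of those $\chi_x$ that are trivial on $\Gamma_\ell$.

*Proof.* The group $G_\ell$ has a reductive model, so it splits over an unramified extension. As $H$ is an inner form of $G_\ell$, inertia acts on $X^*(T)$ through the Weyl group. The formula $s_\alpha x=x\,\alpha^{-\langle x,\alpha^\vee\rangle}$ shows that the Weyl group acts trivially on $N_\lambda$. This proves the first assertion of (a).

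Now let $\ell\ne p$. Let $\mathcal Z$ be the maximal central torus of $\mathcal G_\ell$, and consider the central isogeny
$$f\colon\widetilde{\mathcal G}=\mathcal G_\ell^{\rm sc}\times\mathcal Z\longrightarrow\mathcal G_\ell,\qquad(h,z)\longmapsto hz^n.$$
By (F4) and the choice of $n$,
$$f\bigl(\widetilde{\mathcal G}(\mathbb Z_\ell)\bigr)\subset\Gamma_\ell.\tag{3}$$

In the generic fibre, $\widetilde T=f^{-1}(T)$ is a torus with cocharacter lattice $Y_\lambda$. So $C=\ker f$ is killed by $m$, and $f$ is finite étale over $\mathbb Z_\ell$. The map $\xi\mapsto\xi^m$ gives an identification
$$\mathrm{Hom}(C,\mu_m)=X^*(\widetilde T)/X^*(T)\cong N_\lambda.$$

Every $g\in\mathcal G_\ell(\mathbb Z_\ell)$ has a lift $\tilde g\in\widetilde{\mathcal G}(\mathbb Z_\ell^{\rm ur})$. The group $\mathcal D_\lambda$ is generated by $\mu_m$ and the numbers $\xi(\tilde F)$ with $\xi\in X^*(\widetilde T)$. Inertia fixes $\mu_m$ and $\tilde F$, and it fixes $\xi$ modulo $X^*(T)$. It therefore fixes $\xi(\tilde F)$ modulo $X$. This completes (a).

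For (b), define a continuous homomorphism
$$\partial\colon\mathcal G_\ell(\mathbb Z_\ell)\to C/(\phi-1)C,\qquad \partial g=\phi(\tilde g)\tilde g^{-1}.$$
If $\partial g=1$, the lift can be chosen to be fixed by $\phi$. So (3) gives $\ker\partial\subset\Gamma_\ell$.

For $x\in N_\lambda$ and $c\in C$ we have $(\phi x)(\phi c)=x(c)^\ell$. Hence the character group of $C/(\phi-1)C$ is $N_\lambda[\phi]$. Put
$$\chi_x(g)=x(\partial g)^\ell.$$
Then (iii) follows from duality for finite abelian groups.

Let $\xi\in X^*(\widetilde T)$ represent $x\in N_\lambda[\phi]$. Write $\phi\xi=\xi^\ell\eta$ with $\eta\in X^*(T)$. For $g\in T(\mathbb Q_\ell)\cap\mathcal G_\ell(\mathbb Z_\ell)$ we get
$$\phi\bigl(\xi(\tilde g)\bigr)=(\phi\xi)(\phi\tilde g)=\chi_x(g)\,\xi(\tilde g)^\ell\,\eta(g).\tag{4}$$
Take $g=F$. Then $\xi(\tilde F)$ lifts $x$ and $\eta(F)\in X$, so (4) gives (i).

Finally, take a scalar $g=a\in\mathbb Z_\ell^\times$. A character of $T$ of weight $k$ takes the value $a^k$ on it. If $\mathrm{wt}(x)=0$, write $\mathrm{wt}(\xi^m)=mj$ with $j\in\mathbb Z$. Then $\xi(\tilde a)=\zeta a^j$ for some $\zeta\in\mu_m$, and $\eta(a)=a^{j(1-\ell)}$. Equation (4) becomes $\zeta^\ell a^j=\chi_x(a)\zeta^\ell a^j$, which gives (ii). ∎

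**Corollary 4.** Let $\phi$ be a Frobenius element at $\lambda$, where $\ell\notin S\cup\{p\}$. Let $\varepsilon\ge1$, and let $N\subset X/X^m$ be a subgroup containing the $\varepsilon$-th powers of the elements of $N_\lambda$. Suppose that every $x\in N[\phi]$ with $\delta_\phi(x)=1$ has weight $0$. Then $\Gamma_\ell\supset(\mathbb Z_\ell^\times)^\varepsilon$.

*Proof.* Let $x\in N_\lambda[\phi]$ be such that $\chi_x$ is trivial on $\Gamma_\ell$. Since $F\in\Gamma_\ell$, (i) gives $\delta_\phi(x^\varepsilon)=1$. Hence $\mathrm{wt}(x^\varepsilon)=0$. By (ii), $\chi_x$ is trivial on $(\mathbb Z_\ell^\times)^\varepsilon$. Now apply (iii). ∎

## 5. A reciprocity law: proof of Theorems A and C

Put $\varepsilon=1$ under the hypothesis of Theorem C, and $\varepsilon=2$ otherwise. We show that $\Gamma_\ell\supset(\mathbb Z_\ell^\times)^\varepsilon$ for all but finitely many $\ell$.

### 5.1. A Kummer class with bounded ramification

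For a good prime $v$, put
$$N_v=\bigcap_\lambda N_\lambda\subset X_v/X_v^m.$$
The intersection is over all $\lambda$ above all $\ell\notin S$, including $\ell=p$. By (1), $N_v$ is stable under $\mathrm{Gal}_{\mathbb Q}$. By Lemmas 1 and 2,
$$N_\lambda^{\,\varepsilon}\subset N_v\subset N_\lambda\qquad\text{for every }\lambda.\tag{5}$$

By Lemma 3(a), $N_v$ is unramified outside $S$. Its order is at most $m^r$. By the Hermite–Minkowski theorem, there is a single finite Galois extension $L/\mathbb Q$ such that $\mathrm{Gal}_L$ acts trivially on every $N_v$.

Choose $L$ to contain $K$ and $\mu_m$. Then $L$ is totally imaginary. Let $\Delta=\mathrm{Gal}(L/\mathbb Q)$, and let $S'$ consist of $S$ and the primes ramified in $L$.

Put $M_v=\mathrm{Hom}(N_v,\mu_m)$. The sequence (2) splits as a sequence of $\mathbb Z/m$-modules. Choose a splitting $s$. The cocycle
$$\gamma\longmapsto\bigl(x\mapsto\gamma(s(\gamma^{-1}x))/s(x)\bigr)$$
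defines a class $e_v\in H^1(\mathbb Q,M_v)$. By Lemma 3(a), this class is unramified outside $S\cup\{p\}$.

Let $h\in H^1(\mathbb Q,M_v)$ and $\phi\in\mathrm{Gal}_{\mathbb Q}$. Elements of $(\phi-1)M_v$ are trivial on $N_v[\phi]$. So evaluating a representing cocycle at $\phi$ gives a well-defined homomorphism $h_\phi\colon N_v[\phi]\to\mu_m$.

For $x\in N_v[\phi]$ we have $\delta_\phi(x)=\phi(s(x))/s(\phi x)$. Therefore
$$\delta_\phi(x)=(e_v)_\phi(x)^t.\tag{6}$$

### 5.2. The reflex norm

From now on, $v$ is a good prime of $L$, so $p$ splits completely in $L$. By Kummer theory,
$$H^1(L,M_v)=\mathrm{Hom}(N_v,L^\times/L^{\times m}).$$
Let $a_v$ be the restriction of $e_v$ to $L$. Thus, if $y\in\mathcal D$ lifts $x$, then $\gamma\mapsto\gamma(y)/y$ is the Kummer character of $a_v(x)$. Put
$$\kappa_v=\mathrm{ord}_v\circ a_v\colon N_v\to\mathbb Z/m.$$

Let $x\in N_v$ be represented by an element of $X_v$ of weight $k$. Then $x\bar x$ is the class of $p^k$, and $p^{k/m}$ is a lift of it to $\mathcal D$. So $a_v(x\bar x)=p^k$. Taking valuations gives
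$$\kappa_v(x)+\kappa_v(\bar x)=\mathrm{wt}(x).\tag{7}$$
This identity is our substitute for Hodge symmetry.

Let $J=\prod_{\tau\in\Delta}\mu_m$ be the $m$-torsion of
$$(L\otimes\overline{\mathbb Q})^\times=\prod_{\tau\in\Delta}\overline{\mathbb Q}^\times.$$
The Galois action is $(\gamma z)_\tau=\gamma(z_{\gamma^{-1}\tau})$. An element $b\in L^\times$ embeds as $(\tau b)_\tau$ and has a Kummer class $[b]\in H^1(\mathbb Q,J)$. Define a $\mathrm{Gal}_{\mathbb Q}$-equivariant homomorphism
$$\theta_v\colon J\to M_v,\qquad\theta_v(z)(x)=\prod_{\tau\in\Delta}z_\tau^{\,\kappa_v(\tau^{-1}x)}.$$

**Lemma 5.** If $v=(b)$ is principal, then $e_v-\theta_{v*}[b]$ is unramified outside $S'$.

*Proof.* Both classes are unramified outside $S'\cup\{p\}$. The restriction of $\theta_{v*}[b]$ to $L$ is
$$x\longmapsto\prod_\tau\tau(b)^{\kappa_v(\tau^{-1}x)}.$$
Because $p$ splits completely, the valuation of this product at $v$ is $\kappa_v(x)$. So the restriction of the difference takes values in classes of valuation $0$ modulo $m$ at $v$. Since $p\nmid m$, it is unramified at $v$.

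The inertia groups above $p$ lie in $\mathrm{Gal}_L$ and are conjugate in $\mathrm{Gal}_{\mathbb Q}$. Hence the difference is unramified at $p$. ∎

By Chevalley's theorem [Ch], every finite-index subgroup of $\mathcal O_L^\times$ contains a congruence subgroup. We can therefore choose a nonzero ideal $\mathfrak f\subset\mathcal O_L$ with two properties:

1. Every unit congruent to $1$ modulo $\mathfrak f$ is an $m$-th power.
2. Every $b\equiv1\bmod\mathfrak f$ is the $m$-th power of a local unit at each prime of $L$ above $S'$.

Let $\mathcal V_0$ be the set of good primes $v$ of $L$ that have a generator $b_v\equiv1\bmod\mathfrak f$. It has positive density. For $v\in\mathcal V_0$, put
$$u_v=e_v-\theta_{v*}[b_v].$$

There are only finitely many isomorphism classes of triples $(N_v,\kappa_v,u_v)$. Indeed, $N_v$ is a $\Delta$-module of bounded order. For each such module, only finitely many cohomology classes are unramified outside $S'$.

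So there is a subset $\mathcal V\subset\mathcal V_0$ of positive upper Dirichlet density on which all these triples are isomorphic to one triple $(N,\kappa,u)$. Fix such isomorphisms. They identify the maps $\theta_v$ with a single map $\theta$. By (7), they also identify the weight functions. We obtain the reciprocity law
$$e_v=u+\theta_*[b_v]\qquad(v\in\mathcal V).\tag{8}$$

### 5.3. Prescribing $b_v$ modulo $\ell$

Let $\Sigma_\ell$ be the quotient of $(\mathcal O_L/\ell)^\times$ by its $m$-th powers. For $\ell\notin S'$, its order is at most $q:=m^{[L:\mathbb Q]}$.

**Lemma 6.** For all but finitely many $\ell$, every element of $\Sigma_\ell$ is the class of $b_v$ for infinitely many $v\in\mathcal V$.

*Proof.* Let $\ell_1,\dots,\ell_k$ be distinct exceptions that lie outside $S'$ and are prime to $\mathfrak f$. Consider the kernel of the map of ray class groups
$$\mathrm{Cl}_{\mathfrak f\ell_1\cdots\ell_k}(L)\to\mathrm{Cl}_{\mathfrak f}(L).$$
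It is the quotient of $\prod_i(\mathcal O_L/\ell_i)^\times$ by the units congruent to $1$ modulo $\mathfrak f$. By property 1, it surjects onto $\prod_i\Sigma_{\ell_i}$.

Primes are equidistributed in ray classes. Hence the $b_v$ with $v\in\mathcal V_0$ are equidistributed in $\prod_i\Sigma_{\ell_i}$.

All but finitely many $v\in\mathcal V$ avoid a fixed class in each $\Sigma_{\ell_i}$. So $\mathcal V$ has upper density at most $(1-1/q)^k$. This bounds $k$. ∎

### 5.4. End of the proof

Let $\ell\notin S'$ satisfy the conclusion of Lemma 6. Fix $\lambda$ above $\ell$ and a Frobenius element $\phi$ at $\lambda$.

Evaluating the Kummer cocycle of $b$ at $\phi$ induces an isomorphism
$$\Sigma_\ell\xrightarrow{\ \sim\ }J/(\phi-1)J.\tag{9}$$
Indeed, this is the connecting map for multiplication by $m$ on the torus $\mathrm{Res}_{(\mathcal O_L/\ell)/\mathbb F_\ell}\mathbb G_m$. It is surjective by Hilbert's Theorem 90.

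We now use two different primes of $\mathcal V$.

**Step 1: $u_\phi$ is trivial.** Choose $v\in\mathcal V$ with $v\nmid\ell$ such that $b_v$ is trivial in $\Sigma_\ell$.

Let $x\in N_v[\phi]$. By (5), Lemma 3 provides a character $\chi_x$. The character $\chi_x\circ\rho_\ell$ of $\mathrm{Gal}_L$ has order dividing $m$ and is unramified outside $S'\cup\{\ell\}$.

The generator $b_v$ is an $m$-th power at every place above $S'\cup\{\ell\}$, by property 2 and Hensel's lemma. The field $L$ has no real places. By Artin reciprocity, $\chi_x\circ\rho_\ell$ is therefore trivial on $\mathrm{Frob}_v$.

By Lemma 3(b)(i) and (6), $(e_v)_\phi$ is trivial. By (9), $(\theta_*[b_v])_\phi$ is trivial too. So (8) shows that $u_\phi$ is trivial.

**Step 2: producing the homotheties.** Let $\zeta$ generate $\mu_m$, and let $\iota\in\Delta$ be complex conjugation. Define $z\in J$ by $z_1=z_\iota=\zeta$ and $z_\tau=1$ otherwise. By (7),
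$$\theta(z)(x)=\zeta^{\kappa(x)+\kappa(\bar x)}=\zeta^{\mathrm{wt}(x)}.$$

Choose $v'\in\mathcal V$ with $v'\nmid\ell$ such that $b_{v'}$ maps to the class of $z$ under (9). By (8) and Step 1,
$$(e_{v'})_\phi(x)=\zeta^{\mathrm{wt}(x)}\qquad(x\in N_{v'}[\phi]).$$
By (6), every $x\in N_{v'}[\phi]$ with $\delta_\phi(x)=1$ has weight $0$.

In view of (5), Corollary 4 applies to $v'$ and $N_{v'}$. It gives $\Gamma_\ell\supset(\mathbb Z_\ell^\times)^\varepsilon$. This proves Theorems A and C. ∎

## 6. Proof of Theorem B

For a good prime $v$ of $K$, let $\mathcal U_v$ be the set of $\phi\in\mathrm{Gal}_{\mathbb Q}$ such that every $x\in(X_v/X_v^m)[\phi]$ with $\delta_\phi(x)=1$ has weight $0$.

This set is stable under conjugation. Membership depends only on the action of $\phi$ on $\mathcal D$, which has order $m^{r+1}$. So $\mathcal U_v$ is a union of cosets of an open normal subgroup of index at most $I:=(m^{r+1})!$.

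Apply Corollary 4 with $N=X_v/X_v^m$ and $\varepsilon=1$. It shows that $c_\ell=1$ whenever $\ell\notin S\cup\{p\}$ has a Frobenius element in $\mathcal U_v$.

Fix a generator $\zeta$ of $\mu_m$.

**Lemma 7.** Let $K_1$ be a number field. For all but finitely many good $v$, there is a $\gamma\in\mathrm{Gal}_{K_1}$ such that
$$\gamma(y)=\zeta^{\mathrm{wt}(y^m)}\,y\qquad\text{for all }y\in\widetilde X_v.$$

*Proof.* Let $\mathbb Q^{\rm cm}$ be the union of all CM fields. It contains $\mu_m$ and every $X_v$. Put $K_2=K_1\mathbb Q^{\rm cm}$. By Kummer theory over $K_2$, it suffices to show that every $x\in X_v\cap K_2^{\times m}$ has weight divisible by $m$.

Such an $x$ gives a class in the kernel of
$$(\mathbb Q^{\rm cm})^\times/(\mathbb Q^{\rm cm})^{\times m}\to K_2^\times/K_2^{\times m}.$$
This kernel is finite, because $K_2/\mathbb Q^{\rm cm}$ is finite.

Suppose that $x\in X_v$ and $x'\in X_{v'}$ give the same class, and that the residue characteristics $p,p'$ differ. Then $x/x'=b^m$ with $b\in\mathbb Q^{\rm cm}$, and
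$$(b\bar b)^m=p^{\mathrm{wt}(x)}\,p'^{\,-\mathrm{wt}(x')}.$$
The number $b\bar b$ is totally positive and has a rational $m$-th power. All its conjugates therefore coincide, so it is rational. Hence $m\mid\mathrm{wt}(x)$.

Thus each class in the finite kernel accounts for at most one exceptional residue characteristic. ∎

**Lemma 8.** Every coset of an open normal subgroup $\mathrm{Gal}_{K_1}\subset\mathrm{Gal}_{\mathbb Q}$ meets some $\mathcal U_v$.

*Proof.* By Chebotarev's theorem, the coset contains a Frobenius element $\phi$ at some $\lambda$ above a prime $\ell\notin S$. Infinitely many good primes $v\nmid\ell$ split completely in $K(A[\ell])$. Choose one for which Lemma 7 provides an element $\gamma$.

Since $F\equiv1\bmod\ell$, the closure of $F^{\mathbb Z}$ in $T(\mathbb Q_\ell)$ is a pro-$\ell$ group. So $F=F_1^m$ with $F_1\in T(\mathbb Q_\ell)$.

The map $x\mapsto x(F_1)$ on $X_v=X^*(T)$ induces a $\phi$-equivariant splitting of (2). Hence $\delta_\phi$ is trivial.

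The element $\gamma$ fixes $X_v$ and $\mu_m$. So $\delta_{\gamma\phi}$ has the same domain as $\delta_\phi$, and
$$\delta_{\gamma\phi}(x)=\gamma(y^\ell)/y^\ell=\zeta^{\ell\,\mathrm{wt}(x)}.$$
Therefore $\gamma\phi\in\mathcal U_v$, and $\gamma\phi$ lies in the given coset. ∎

We can now finish the proof. Let $\mathcal U$ be a finite, possibly empty, union of sets $\mathcal U_v$. Its complement is a finite disjoint union of cosets of some open normal subgroup.

By Lemma 8, each of these cosets meets some $\mathcal U_v$. The intersection then has at least $1/I$ of the Haar measure of the coset. So adding finitely many sets $\mathcal U_v$ to $\mathcal U$ multiplies the measure of the complement by at most $1-1/I$.

For every $k$, some finite union of the $\mathcal U_v$ therefore has a complement of measure at most $(1-1/I)^k$. By Chebotarev's theorem, the primes with $c_\ell\neq1$ have upper natural density at most $(1-1/I)^k$. Letting $k\to\infty$ proves Theorem B. ∎

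**Remark.** The hypothesis of Theorem C was used only in Lemma 2. Section 5 thus proves Lang's conjecture for any $A$ such that, for each good $v$, the lattice $Q_\lambda$ is independent of $\lambda$. By the proof of Lemma 1, this holds (after enlarging $S$) whenever $G_\ell$ is simply laced for all large $\ell$. Any counterexample must therefore have a factor of type $B_k$ or $C_k$, with $k\ge2$, in $G_\ell$ for infinitely many $\ell$.
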